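# Conditional Lower Bound for Clique from Set Cover and Tree Patterns

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $k$-Clique problem is the case of Subgraph Isomorphism in which the pattern is a complete graph on $k$ vertices and the host has $N$ vertices. The standard evidence that it requires time $N^{\Omega(k)}$ was the Exponential Time Hypothesis (ETH), which was recently refuted. We derive this lower bound, with an explicit exponent, from Set Cover. If $k$-Clique can be solved in time $O(N^{k/6})$ for even one fixed $k\ge 12$, then Set Cover with $n$ elements and $m$ sets of arbitrary size can be solved in time $2^{0.99n}\mathrm{poly}(m)$. This would refute the Log-Set Cover Conjecture of Krauthgamer and Trabelsi [STACS 2019], which remains open. The same conjecture excludes time $N^{k/6}$ for $k$-SUM, and time $2^{N/6}$ for CNF-SAT with $N$ variables and polynomially many clauses.

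The reduction also applies to tree patterns. An $f(k)N^{o(k)}$-time algorithm for $k$-Clique would give, for every $\varepsilon>0$, algorithms that find a $k$-node tree in time $2^{\varepsilon k}\mathrm{poly}(N)$ and compute the chromatic number of an $n$-vertex graph in time $O(2^{\varepsilon n})$. Moreover, tree patterns admit such algorithms if and only if Set Cover does.

## 1 Introduction

In Subgraph Isomorphism one is given an $N$-vertex host graph and a $k$-vertex pattern, and must decide whether the host contains a copy of the pattern. When the pattern is a tree, the problem is called kTree and can be solved in time $O^*(2^k)$ [KW16], where $O^*(\cdot)$ suppresses factors polynomial in the input size. When the pattern is a clique, all known algorithms take time $N^{\Omega(k)}$, and Chen, Huang, Kanj and Xia [CHKX06] showed that this is necessary under ETH. Their theorem underlies many other lower bounds, including the $N^{\Omega(\sqrt k)}$ bounds for planar and geometric problems that go through Grid Tiling [CFK+15, Chapter 14].

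ETH was refuted in October 2026 by OpenAI [Ope26] and independently by Anthropic (see [CMZ26, KKN26]). The Set Cover Conjecture of [CDL+16], which concerns sets of constant size, was refuted soon afterwards [CMZ26, KKN26]. Set Cover with larger sets has resisted these methods. Its input is a collection of $m$ subsets of $[n]$ and a budget $s$, and the question is whether at most $s$ of the sets cover $[n]$. The *Log-Set Cover Conjecture* (Log-SeCoCo) of Krauthgamer and Trabelsi [KT19] states that for every fixed $\varepsilon>0$ there is $\Delta=O(\varepsilon^{-1}\log n)$ such that Set Cover with sets of size at most $\Delta$ cannot be solved in time $O^*(2^{(1-\varepsilon)n})$. As in [CMZ26], we allow bounded-error randomized algorithms throughout.

Our main result, proved in Section 2, shows that this conjecture can replace ETH in the lower bound for $k$-Clique. It also covers $k$-SUM, which asks to choose one integer from each of $k$ lists of $N$ integers so as to reach a given sum.

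**Theorem 1.1.** *If for some fixed $k\ge12$, $k$-Clique can be solved in time $O(N^{k/6})$, or $k$-SUM on $b$-bit integers can be solved in time $N^{k/6}\mathrm{poly}(b)$, then Set Cover can be solved in time $O^*(2^{0.99n})$.*

Consequently, every lower bound that used ETH only to exclude time $f(k)N^{o(k)}$ for $k$-Clique holds under Log-SeCoCo. Section 3 treats two other standard sources of hardness. In the *colored* version of Subgraph Isomorphism, each pattern vertex must be mapped into its own prescribed class of host vertices.

**Theorem 1.2.** *Assume Log-SeCoCo.*

1. *There is a constant $c$ such that CNF-SAT with $N$ variables and at most $N^c$ clauses cannot be solved in time $O^*(2^{N/6})$.*
2. *There are a constant $c'>0$ and an infinite family of patterns of maximum degree $4$ such that, for each $k$-vertex pattern in the family, Colored Subgraph Isomorphism cannot be solved in time $O(N^{c'k/\log^2k})$.*

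If no explicit exponent is required, a much weaker assumption suffices for $k$-Clique. Say that a problem with parameter $k$ has *base $1$* if for every fixed $\varepsilon>0$ it can be solved in time $O^*(2^{\varepsilon k})$, where the degree of the polynomial may depend on $\varepsilon$. The $p$-Partial Cover problem asks whether $s$ sets can cover at least $p$ elements. The kMLD problem asks whether a monotone arithmetic circuit computes a polynomial with a multilinear monomial of degree $k$.

**Theorem 1.3.** *Among Set Cover (with parameter $n$), $p$-Partial Cover, kTree and kMLD, either all four problems have base $1$ or none does. If $k$-Clique can be solved in time $f(k)N^{o(k)}$, then all four have base $1$, and so does Chromatic Number, parameterized by the number of vertices.*

The proof appears in Section 4. It follows that the impossibility of time $O^*(1.001^k)$ for tree patterns would already exclude time $f(k)N^{o(k)}$ for cliques.

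All these results are reductions. We do not decide whether the base $2$ for Set Cover and kTree can be improved, and we do not claim that the constant $1/6$ is optimal. None of our proofs relies on the refutation of ETH.

**Prior Work.** Krauthgamer and Trabelsi [KT17] proved that an $O^*((2-\varepsilon)^k)$-time algorithm for kTree would improve the base for Set Cover, and in [KT19] they gave a converse for spanning trees. The equivalence in Theorem 1.3 is a converse for all $k$, but for base $1$ rather than $2-\varepsilon$. Under ETH, time $N^{o(k)}$ was excluded for $k$-SUM [PW10], and time $N^{o(k/\log k)}$ for colored patterns with $k$ edges [Mar10]. Theorem 1.2 recovers the latter bound up to one logarithm. A different source of hardness for cliques is dense Max-Cut, through the reduction of Williams [Wil05].

Cutting a cover into a constant number of equal blocks is a known step [BK24, Pra24]. With $k$ blocks it gives a $k$-Clique instance on $2^{\Theta(n\log k/k)}$ vertices, and hence only the lower bound $N^{\Omega(k/\log k)}$.

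The closest works to ours are by Koana, Kumabe and Nederlof [KKN26] and by Chen, Mao and Zhang [CMZ26]. They observed that every part of a canonical cover is determined by its union, and used a container argument to reduce the number of sets when the sets are small. We take this idea from them. We apply it to blocks of linear size, where it removes the factor $\log k$ and places no restriction on the input sets. Their container bounds, applied to these blocks, would give an exponent of about $k/8$. Lemma 2.1 obtains $k/6$ by letting the size of each container depend on the cost of guessing it.

## 2 Reduction to $k$-Clique

This section proves Theorem 1.1. Logarithms are binary and $H$ is the binary entropy function. We use the bound $\binom{n}{\le\alpha n}\le2^{H(\alpha)n}$ for $\alpha\le1/2$. Randomized subroutines are repeated polynomially many times, so that with high probability all calls are correct.

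Our reductions pass through the following problem. An instance of *Disjoint Sets* consists of families $F_1,\dots,F_t$ of subsets of $[n]$. A *solution* is a choice of pairwise disjoint sets $S_i\in F_i$, one for each $i$. A *subinstance* consists of nonempty subfamilies $\Gamma_i\subseteq F_i$, and its *volume* is $\mathrm{vol}(\Gamma)=\prod_i|\Gamma_i|$. The main step is the following lemma.

**Lemma 2.1.** *Fix an integer $r\ge1$. Consider an instance of Disjoint Sets whose sets have size at most $d$, and an integer $1\le\ell\le t-r$. Let $M=2^t\binom{n}{\le\ell d}$, and let $T$ be an integer satisfying*
$$T^{\,1-(1-\ell/t)^r}\ge M. \tag{1}$$
*In time $2^tM\cdot\sum_i|F_i|\cdot\mathrm{poly}(n,t,\log T)$, one can list subinstances such that:*

*(a) for every solution, some listed subinstance has a solution with the same union;*

*(b) $\sum_\Gamma\mathrm{vol}(\Gamma)^{1/r}\le2^tT$, where the sum is over the listed subinstances;*

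*(c) every family in a listed subinstance has at most $T^{r/(t-\ell)}$ members.*

Two standard steps connect this lemma to Set Cover and to $k$-Clique.

**Lemma 2.2.** *For every fixed $t\ge2$, Set Cover reduces in time $O^*(2^{H(1/t)n})$ to deciding whether one of polynomially many Disjoint Sets instances has a solution. Each instance has $t$ families of $d$-element subsets of $[td]$, where $d=\lceil n/t\rceil$.*

*Proof.* We may assume $s\le n$. Add $td-n$ dummy elements. Enumerate all subcollections $A$ of at most $t-1$ input sets, and all integers $b_1,\dots,b_t\ge0$ with $|A|+\sum_ib_i\le s$. Let $F_i$ contain a $d$-element set $X$ if the non-dummy elements of $X\setminus\bigcup A$ can be covered by at most $b_i$ input sets. Dynamic programming over subsets of size at most $d$ computes these families.

A solution partitions $[td]$, so it yields a cover of size at most $s$. Conversely, given such a cover, assign every element to one set of the cover that contains it. List the elements so that those assigned to the same set are consecutive, append the dummies, and cut the list into $t$ blocks of size $d$. At most $t-1$ sets have assigned elements in more than one block; let them form $A$. Let $b_i$ count the other sets that have assigned elements in block $i$. The blocks then form a solution. ∎

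The second step is the grouping argument of [NP85].

**Lemma 2.3.** *Suppose that $k$-Clique can be solved in time $O(N^{k/r})$ for a fixed $k\ge2r$. Consider a constant number of nonempty lists, each of size at most $\mu$, whose sizes have product $V$. Suppose that compatibility of two entries can be tested in time $\mathrm{poly}(n)$. Then one can decide in time $V^{1/r}\mu^{k/r}\mathrm{poly}(n)$ whether there are pairwise compatible entries, one from each list.*

*Proof.* Distribute the lists among $k$ groups, always adding the next list to a group whose current product of sizes is smallest. That product is at most $V^{1/k}$, so every final product is at most $V^{1/k}\mu$.

For each group, create a vertex for every pairwise compatible choice from its lists. An empty group contributes one vertex. Join vertices of different groups if all their entries are compatible. The $k$-cliques of this graph are exactly the required choices. The graph has $N\le kV^{1/k}\mu$ vertices, and constructing it takes $O(N^2)\le O(N^{k/r})$ tests. ∎

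*Proof of Theorem 1.1.* Fix a multiple $t\ge10$ of $5$ such that $(k/6)H(1/t)\le0.01$. By Lemma 2.2, it suffices to solve Disjoint Sets with $n=td$ and all sets of size $d$. Every family then has at most $\mu=2^{H(1/t)n}$ members.

Apply Lemma 2.1 with
$$r=6,\qquad \ell=t/5,\qquad T=2^{\lceil0.98n\rceil+2t}.$$
We have $\log M\le t+H(1/5)n\le t+0.722n$. Also $1-(4/5)^6=0.737856$ and $0.737856\cdot0.98>0.723$, so (1) holds. Listing the subinstances takes time $O^*(2^{0.722n}\mu)$. By Lemma 2.3 and property (b), solving all of them takes time
$$O^*\Big(\mu^{k/6}\sum_\Gamma\mathrm{vol}(\Gamma)^{1/6}\Big)\le O^*(2^{0.01n}\cdot2^{0.98n}).$$

For $k$-SUM, encode a set $S$ by the integer $\sum_{u\in S}(t+1)^u$. Adding $t$ such numbers creates no carries in base $t+1$. Thus $t$ sets partition $[n]$ exactly when their codes add up to the code of $[n]$. Group the families of a subinstance as in Lemma 2.3, and list all the sums within each group. This gives a $k$-SUM instance with lists of size at most $\mathrm{vol}(\Gamma)^{1/k}\mu$ and $O(n)$-bit integers, so the same time bound applies. ∎

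The intuition for Lemma 2.1 is as follows. Once ties are broken consistently, any $\ell$ sets of a solution are determined by their indices and their union, so there are at most $M$ candidates for them. We guess some sets of the solution and count the candidates consistent with the guess. Only a few guesses can leave many candidates, and these may receive large subinstances. If the subinstance misses a set of the solution, then adding that set to the guess sharply reduces the number of candidates. Condition (1) ensures that this cannot happen $\ell$ times.

*Proof of Lemma 2.1.* An *item* is a pair $(i,S)$ with $S\in F_i$. A *selection* is a set of items with distinct indices and pairwise disjoint sets. Fix a linear order on each $F_i$, and compare two selections with the same indices at the smallest index where they differ. A selection is *canonical* if it is first among all selections with the same indices and the same union.

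Every subset $\tau$ of a canonical selection $\sigma$ is canonical. Otherwise, replace $\tau$ by an earlier selection with the same indices and union. The result is a selection that has the indices and union of $\sigma$ and precedes it, a contradiction.

Let $\mathcal C$ be the collection of canonical selections with exactly $\ell$ items. Each is determined by its indices and its union, hence $|\mathcal C|\le M$. For a set $\sigma$ of items, define
$$\deg(\sigma)=|\{\tau\in\mathcal C:\sigma\subseteq\tau\}|,\qquad B(\sigma)=\frac{T\deg(\sigma)}{M}.$$
Condition (1) implies $T\ge M$. Therefore, whenever $\deg(\sigma)\ge1$,
$$1\le T/M\le B(\sigma)\le T. \tag{2}$$

We construct a subinstance $\Gamma(\sigma)$ for every $\sigma$ with $|\sigma|<\ell$ and $\deg(\sigma)\ge1$. Put $D(\sigma)=B(\sigma)^{r/(t-|\sigma|)}$. If $(i,S)\in\sigma$, let $\Gamma_i(\sigma)=\{S\}$. For every other index $i$, let
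$$\Gamma_i(\sigma)=\Big\{S\in F_i:\ \deg(\sigma\cup\{(i,S)\})\ge\frac{\deg(\sigma)}{D(\sigma)}\Big\}.$$
We list $\Gamma(\sigma)$ unless one of its families is empty.

A member of $\mathcal C$ has at most one item with index $i$. Hence $\sum_{S\in F_i}\deg(\sigma\cup\{(i,S)\})\le\deg(\sigma)$, and so $|\Gamma_i(\sigma)|\le D(\sigma)$. Together with (2), this proves (c). It also gives
$$\mathrm{vol}(\Gamma(\sigma))\le D(\sigma)^{t-|\sigma|}=B(\sigma)^r.$$
Every member of $\mathcal C$ has $2^\ell$ subsets, so $\sum_\sigma B(\sigma)\le(T/M)\cdot2^\ell|\mathcal C|\le2^tT$. This proves (b).

For (a), let $\sigma^*$ be the canonical solution with the given union. All its $\ell$-item subsets belong to $\mathcal C$, so every subset with at most $\ell$ items has positive degree. Suppose that no listed subinstance contains $\sigma^*$. We construct subsets $\emptyset=\sigma_0\subset\sigma_1\subset\dots\subset\sigma_\ell$ of $\sigma^*$ with $|\sigma_j|=j$.

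Given $\sigma_j$ with $j<\ell$, some item $(i,S)\in\sigma^*\setminus\sigma_j$ has $S\notin\Gamma_i(\sigma_j)$. Adding it to $\sigma_j$ gives $\sigma_{j+1}$ with $B(\sigma_{j+1})<B(\sigma_j)/D(\sigma_j)$. By (2) and Bernoulli's inequality,
$$\log B(\sigma_{j+1})<\Big(1-\frac r{t-j}\Big)\log B(\sigma_j)\le\Big(\frac{t-j-1}{t-j}\Big)^r\log B(\sigma_j).$$
The product telescopes, giving $B(\sigma_\ell)<T^{(1-\ell/t)^r}$. By (1), the right side is at most $T/M$, which contradicts (2).

It remains to bound the running time. We generate the canonical selections in order of size. To pass from size $j$ to size $j+1\le\ell$, extend each canonical selection by every admissible item, and keep the first result for each index set and union. This is correct because subsets of canonical selections are canonical. At most $M$ selections are kept at each size. All positive degrees are then computed by enumerating the subsets of each member of $\mathcal C$.

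There are at most $2^\ell M$ choices of $\sigma$, and for each we test every item. After raising both sides to the power $t-|\sigma|$, the test is a comparison of rational numbers with $\mathrm{poly}(n,t,\log T)$ bits. ∎

## 3 Reductions to CNF-SAT and to Bounded-Degree Patterns

This section proves Theorem 1.2. For the first part we let the number of families grow with $n$, so that property (c) gives families of polynomial size.

*Proof of Theorem 1.2(1).* Suppose that the stated algorithm exists for every $c$. We show that for every constant $C\ge1$, Set Cover with sets of size at most $C\log n$ can be solved in time $O^*(2^{0.99n})$. This contradicts Log-SeCoCo.

For large $n$, set
$$t=5\Big\lfloor\frac{n}{5\cdot10^4\,C\log n}\Big\rfloor,\qquad d=\frac nt+C\log n=O(\log n).$$
A cover with at most $s\le n$ sets yields a partition of $[n]$ into at most $s$ pieces, each contained in an input set. Distribute the pieces among $t$ blocks, always adding to a smallest block. Every block then has at most $d$ elements.

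Enumerate the block sizes $d_i\le d$ with $\sum_id_i=n$, and budgets $b_i$ with $\sum_ib_i\le s$. There are at most $\binom{n+t}{t}^2=2^{o(n)}$ choices. Let $F_i$ consist of the $d_i$-element sets that can be covered by at most $b_i$ input sets. These families can be computed in time $O^*(2^{O(\log^2n)})$. A cover exists if and only if one of the resulting Disjoint Sets instances has a solution.

Apply Lemma 2.1 with $r=6$, $\ell=t/5$ and $T=2^{\lceil0.98n\rceil+2t}$. Here $\ell d\le0.20002n$ and $H(0.20002)<0.722$, so (1) holds as before. By (c), each family $\Gamma_i$ has at most $T^{7.5/t}=n^{O(1)}$ members.

For each subinstance, encode the choice from $\Gamma_i$ by $\lceil\log|\Gamma_i|\rceil$ Boolean variables. Use one clause to exclude each unused code, and one to exclude each pair of intersecting sets from different families. Add $t$ unused variables. The formula is satisfiable exactly when the subinstance has a solution. Its number of variables satisfies
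$$t\le N\le\log\mathrm{vol}(\Gamma)+2t,$$
and it has $n^{O(1)}=N^{O(1)}$ clauses. By (b), solving all the formulas takes time $O^*(2^{t/3}\cdot2^tT)=2^{0.98n+o(n)}$. The enumeration of sizes and budgets contributes only another factor $2^{o(n)}$. ∎

The second part does not need Lemma 2.1. It checks disjointness along a butterfly network.

*Proof of Theorem 1.2(2).* Let $t=2^h$ be a sufficiently large constant. The pattern has a vertex $(a,b)$ for every pair of binary strings with $|a|+|b|=h$, so $k=(h+1)t$. For nonempty $b$, let $b^-$ be $b$ without its last bit, and join $(a,b)$ to $(a0,b^-)$ and to $(a1,b^-)$. The maximum degree is $4$.

Take an instance from Lemma 2.2, write $n=td$, and index its families by $\{0,1\}^h$. Give each element an independent uniform label in $\{0,1\}^h$. Let $U_b$ be the set of elements whose label begins with $b$.

The host graph has the following classes, and each of its vertices has a *value*. If $b$ is empty, the class of $(a,b)$ is $F_a$, and each set is its own value. Otherwise, the class consists of all pairs $(X_0,X_1)$ of disjoint subsets of $U_b$, each of size at most $n/t$, and the value is $X_0\cup X_1$. For $e\in\{0,1\}$, join this pair to a vertex of value $X$ in the class of $(ae,b^-)$ whenever $X_e=X\cap U_b$.

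A colored copy of the pattern chooses sets $S_i\in F_i$. By induction on $|b|$, its value at $(a,b)$ is the disjoint union of the sets $S_i\cap U_b$ over all $i$ beginning with $a$. The vertices with empty $a$ therefore show that the $S_i$ form a solution.

Conversely, fix a solution. By the Chernoff bound, with probability $1-o(1)$ every $S_i$ has at most $2n/t^2$ elements of each label. At $(a,b)$, let $X_e$ be the union of $S_i\cap U_b$ over all $i$ beginning with $ae$. This union involves $t/2$ pairs of an index and a label, so $|X_e|\le n/t$. These choices form a colored copy.

The host has $N\le k\cdot2^{2H(1/t)n}$ vertices, and $H(1/t)=O(\log^2k/k)$. For a small absolute constant $c'$ and all large $t$, both $N^2$ and $N^{c'k/\log^2k}$ are $O(2^{n/2})$. The stated algorithm would thus solve Set Cover in time $O^*(2^{n/2})$. ∎

## 4 Algorithms for kTree and Chromatic Number

This section proves Theorem 1.3. We show that for each of the four problems, having base $1$ is equivalent to the following statement.

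> $(\star)$ For every $\varepsilon>0$ there are arbitrarily large constants $t$ such that Disjoint Sets with $t$ families, and sets of size at most $n/t$, can be solved in time $O^*(2^{\varepsilon n})$.

**Lemma 4.1.** *If $k$-Clique can be solved in time $f(k)N^{o(k)}$, then $(\star)$ holds.*

*Proof.* Choose $r\ge2$ with $2H(1/r)\le\varepsilon/2$, and then $k\ge2r$ such that $k$-Clique can be solved in time $O(N^{k/r})$. Let $t\ge2r$ be any multiple of $r$ with $(k/r)H(1/t)\le\varepsilon/2$. Apply Lemma 2.1 with $\ell=t/r$ and $T=M^2$. Condition (1) holds because $(1-1/r)^r<1/2$. Since $T=O(2^{\varepsilon n/2})$, Lemma 2.3 and property (b) give total time $O^*(2^{\varepsilon n})$. ∎

The next lemma combines color-coding [AYZ95] with the usual decomposition of a parse tree into small pieces. Our circuits have addition and multiplication gates of fan-in two, and their inputs are variables and the constants $0$ and $1$.

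**Lemma 4.2.** *If $(\star)$ holds, then kMLD has base $1$.*

*Proof.* Fix $\varepsilon>0$ and an integer $L\ge2$ with $1-1/L\ge2^{-\varepsilon/2}$. Color the variables independently and uniformly with $n=Lk$ colors, and replace each variable of color $u$ by $x_u$. A fixed multilinear monomial of degree $k$ stays multilinear with probability at least $(1-1/L)^k\ge2^{-\varepsilon k/2}$, and no other monomial becomes multilinear unless it already was. It therefore suffices to solve the colored instance in time $O^*(2^{\varepsilon k/2})$.

Take $t$ from $(\star)$ with parameter $\varepsilon/(2L)$, large enough that $H(1/t)+2/t\le\varepsilon/(2L)$. We may assume $k\ge t$, since bounded $k$ takes polynomial time.

A *parse tree* is obtained by unfolding the circuit from its output, keeping both children of a multiplication gate and one child of an addition gate. As there are no cancellations, the monomials are exactly the nonzero products of the leaves of parse trees.

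Consider a parse tree with $k$ variable leaves. As long as more than $k/t$ of them remain, take a deepest node with more than $k/t$ variable leaves in its subtree, and detach this subtree, leaving a placeholder. The detached piece has at most $2k/t\le n/t$ variable leaves. Fewer than $t$ pieces are detached, and the remainder is one more piece. Number the pieces in this order. Piece $i$ has a root gate $g_i$ and $k_i$ variable leaves. Unless it is the last piece, its placeholder lies in some piece $\pi(i)>i$.

Enumerate all such data, requiring that $k_i\le n/t$, that $\sum_ik_i=k$, and that the last root is the output gate. There are polynomially many choices. For each $i$, form a circuit in which every gate $g$ is replaced by
$$g+\sum_{j:\ \pi(j)=i,\ g_j=g}y_j,$$
where the $y_j$ are new variables. Let $F_i$ contain a $k_i$-element set $X$ if the replacement of $g_i$ has the monomial $\prod_{u\in X}x_u\prod_{j:\pi(j)=i}y_j$. For each $X$, this is tested in time $O^*(4^{k_i+t})$ by recording which divisors of the monomial occur at each gate. If there are fewer than $t$ pieces, add families $\{\emptyset\}$.

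The pieces of a multilinear monomial of degree $k$ give a solution for the corresponding data. Conversely, a solution gives for each $i$ a partial parse tree rooted at $g_i$, with exactly one placeholder, at gate $g_j$, for each $j$ with $\pi(j)=i$. Substituting these trees into their placeholders gives a parse tree of the output, whose monomial is multilinear of degree $k$. By the choice of $t$, constructing and solving the instances takes time $O^*(2^{\varepsilon k/2})$. ∎

*Proof of Theorem 1.3.* By Lemma 4.2, $(\star)$ implies that kMLD has base $1$. Both kTree and $p$-Partial Cover reduce to kMLD with the same parameter [KW16]. For kTree, root the pattern and define, for a pattern node $a$ and a host vertex $v$,
$$P_{a,v}=x_v\prod_{a'\text{ child of }a}\ \sum_{v'\text{ adjacent to }v}P_{a',v'}.$$
The polynomial $\sum_vP_{\mathrm{root},v}$ has a multilinear monomial exactly when the pattern occurs. For $p$-Partial Cover, use $\big(\sum_S\prod_{u\in S}(1+x_u)\big)^s$. Set Cover is the case $p=n$.

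Next, suppose that kTree has base $1$. We solve the instances of Lemma 2.2, using degrees to control the embedding as in [KT17]. The host has a center adjacent to $t$ hubs, and each of these $t+1$ vertices has $d+2$ private leaves. It also has a vertex for each element. For each $S\in F_i$, it has a vertex adjacent to hub $i$ and to the elements of $S$. The pattern has the same center, hubs and private leaves, and each hub has one additional child with $d$ leaves. Its size is at most $3n+O(t)$.

In the host, the only edges between vertices of degree at least $d+2$ join the center to the hubs. Since $t\ge2$, every embedding maps the center to the center and the hubs onto the hubs. Each additional child must then go to a set vertex, and its leaves to the $d$ elements of that set. Thus an embedding exists exactly when there is a solution. The host has size $O^*(2^{H(1/t)n})$. Choosing $t$ large compared with the degree of the polynomial in the kTree algorithm shows that Set Cover has base $1$.

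Now suppose that Set Cover has base $1$, and consider an instance as in $(\star)$. Enumerate the sizes $d_i$ of the chosen sets, and restrict each $F_i$ accordingly. Write $n-\sum_id_i$ as a sum of $t$ nonnegative integers, each at most $\lceil n/t\rceil$. For each summand, add the family of all subsets of that size. Give each of the $2t$ families a new private element, and insert it into all members of that family.

A cover with $2t$ sets must use exactly one set from each family. Their sizes within $[n]$ sum to $n$, so they are disjoint. Conversely, every solution with the chosen sizes extends to such a cover. There are $O^*(2^{H(1/t)n})$ sets, so $(\star)$ holds for all sufficiently large $t$. This proves the equivalence, and Lemma 4.1 gives the implication from $k$-Clique.

It remains to treat Chromatic Number on an $n$-vertex graph $G$. A color class may be too large to fit in a block, so we handle large and small classes separately.

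Fix a small $\eta>0$ with $1/\eta$ an integer. Define constants $1=t_0<t_1<\dots<t_{1/\eta}$ as follows. Given $q=t_{i-1}$, choose $r\ge4$ with
$$2H(2/r)\le\eta\qquad\text{and}\qquad\log(q+1)\le\eta r.$$
Choose $k\ge2r$ such that $k$-Clique can be solved in time $O(N^{k/r})$. Then choose a multiple $t=t_i$ of $r$, larger than $q$ and $2r$, such that both $H(2/t)+4/t$ and $\log(q+1)/t$ are at most $\eta/k$.

Fix an optimal coloring. For some $i$, the classes with size in $(n/t_i,\,n/t_{i-1}]$ have a union $Y$ of size at most $\eta n$. Enumerate $i$ and $Y$, compute $\chi(G[Y])$ in time $O^*(3^{\eta n})$, and use the constants $q,r,k,t$ of step $i$. Fewer than $q$ classes are *large*, meaning of size greater than $n/q$. The remaining classes outside $Y$ have size at most $n/t$, so they can be distributed greedily among $t$ groups with at most $2n/t$ vertices each.

Split $V(G)\setminus Y$ arbitrarily into parts $W_1,\dots,W_t$ of size at most $\lceil n/t\rceil$. Enumerate the number $q'\le q$ of large classes, the number $e_j$ of their vertices in each $W_j$, and the size $d_j\le2n/t$ and number of colors $b_j$ of each group. Require $\sum_j(d_j+e_j)=n-|Y|$. Define two kinds of lists:

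- $F_j$ contains the $d_j$-element sets $X\subseteq V(G)\setminus Y$ with $\chi(G[X])\le b_j$.
- $\Lambda_j$ contains all proper colorings of $e_j$-element subsets of $W_j$ with colors from $[q']$.

Two entries are compatible if their vertex sets are disjoint and, when both are colorings, no edge between them is monochromatic. A pairwise compatible choice covers $V(G)\setminus Y$ by the condition on sizes. It therefore yields a coloring of $G$ with at most $\chi(G[Y])+q'+\sum_jb_j$ colors. The optimal coloring gives such a choice for which this number equals $\chi(G)$.

Apply Lemma 2.1 to $F_1,\dots,F_t$ with $d=2n/t$, $\ell=t/r$ and $T=M^2=O(2^{\eta n})$. Property (a) preserves the union of the chosen sets, and hence their compatibility with the chosen colorings. Solve each subinstance, together with $\Lambda_1,\dots,\Lambda_t$, by Lemma 2.3.

Every list has size $O(2^{\eta n/k})$ and can be constructed in time $O^*(2^{\eta n})$. Moreover, $\prod_j|\Lambda_j|\le(q+1)^n\le2^{\eta rn}$. By (b), the time for each $Y$ is $O^*(2^{3\eta n})$. The total is $O^*(2^{(H(\eta)+3\eta)n})$, and $\eta$ can be arbitrarily small. ∎
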